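\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=3cm,letterpaper]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Cont}{Cont}

\newtheorem{question}{Question}
\newtheorem*{answer}{Answer}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\title{Arc spaces and the Nash problem:\\ Finite models and Decidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

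\begin{document}

\maketitle

\begin{abstract}
The arcs centered in the singular locus of an algebraic variety fall into finitely many irreducible families, the Nash components. In dimension three and higher these need not match the essential divisors of a resolution, and they have been determined only for special classes of singularities.

We prove that an arc not contained in the singular locus lies in the closure of a given constructible set of arcs if and only if an explicit point lies in the closure of an explicit constructible subset of a finite-dimensional affine space. For varieties of any dimension it follows that:
\begin{itemize}
 \item the generalized Nash problem, that is, the inclusion problem for maximal divisorial sets, is decidable in every characteristic;
 \item the Nash components of a variety of characteristic zero can be computed;
 \item their number is a constructible function in families of characteristic zero, and it is preserved by reduction modulo almost all primes.
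\end{itemize}

\noindent\emph{MSC:} 14E18, 14B05, 14Q20. \emph{Keywords:} arc space, Nash problem, maximal divisorial set, curve selection lemma, decidability.
\end{abstract}

\section{Introduction}

An arc on an affine variety $X\subseteq\AA^N$ is a tuple of formal power series $(x_1(t),\ldots,x_N(t))$ satisfying the equations of $X$. Comparing coefficients gives countably many polynomial equations in countably many unknowns, and the scheme $X_\infty$ that they define is the arc space of $X$. When $X=\AA^N$, the sequences of coefficients are unconstrained. When $X$ is smooth, the arc space is a tower of affine bundles, so the closure of a set of arcs defined by conditions modulo $t^n$ can be computed modulo $t^n$. This fails at a singular point. On a nodal curve, for instance, an arc of order two along one branch agrees modulo $t^2$ with a limit of arcs of order one along the other branch, but it is not itself such a limit.

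Nash~\cite{Nash} observed that, in characteristic zero, the arcs centered in the singular locus form finitely many irreducible components, and that each of them comes from an essential divisor over $X$. He asked whether every essential divisor occurs. This is so for toric varieties~\cite{IK} and for surfaces~\cite{FP}. Ishii and Koll\'ar~\cite{IK} found counterexamples in dimension at least four, and de Fernex~\cite{dF} and Johnson and Koll\'ar~\cite{JK} found them in dimension three. What remains is the problem of determining which divisors do give components; see the survey~\cite{dFsurvey}. Sufficient conditions are known: an essential divisor that is not uniruled gives a component~\cite{LR}, and so does a terminal valuation~\cite{dFD}. There are also descriptions for particular classes, such as $cA$-type singularities~\cite{JK} and varieties with a torus action of complexity one~\cite{BLM}.

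Every divisorial valuation $v$ on $X$ determines an irreducible closed set of arcs $C_X(v)$, called its maximal divisorial set~\cite{ELM,Ishii08}. The \emph{generalized Nash problem}, due to Ishii~\cite{Ishii08}, is to determine when $C_X(v)\subseteq C_X(w)$. It contains the previous problem, because the Nash components are the maximal elements among finitely many sets of this form. The inclusions are known for toric valuations~\cite{Ishii04}, and on a smooth surface they depend only on combinatorial data~\cite{FPP}. On an affine variety the inequality $v\geqslant w$ on regular functions is necessary for the inclusion, but it is not sufficient~\cite{Ishii08}.

From the point of view of computation, one has to compare two prime ideals in a polynomial ring in infinitely many variables. If the inclusion fails, then a polynomial in finitely many coefficients shows this, and a search will find it. The difficulty on a singular variety is to know when the search may stop. We are not aware of an earlier procedure that decides the inclusion on an arbitrary variety. We address the following questions.

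\begin{question}[closure of a constructible set]
Let $C$ be a set of arcs defined by conditions on finitely many coefficients, and let $\gamma$ be an arc not contained in the singular locus. Does the relation $\gamma\in\overline{C}$ reduce to a statement about explicit varieties of finite dimension?
\end{question}

\begin{answer}
Yes (Theorem~\ref{thm:main}).
\end{answer}

\noindent
The theorem also shows that $\gamma$ is then the limit of a formal one-parameter family of arcs in $C$. The closest earlier result is Reguera's curve selection lemma~\cite{Reguera}. It starts at the generic point of a generically stable set and produces a family that leaves this set inside a given larger one. Versions for other arcs are studied in~\cite{Nguyen}.

\begin{question}[the generalized Nash problem]
Given a variety $X$ and divisorial valuations $v$ and $w$, can one decide whether $C_X(v)\subseteq C_X(w)$?
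\end{question}

\begin{answer}
Yes, in every dimension and every characteristic (Theorem~\ref{thm:decide}).
\end{answer}

\noindent
The test takes place over the ground field, which may be countable. In contrast, the criteria of~\cite{LR,FdB} in terms of families defined over the ground field use very general arcs and assume that this field is uncountable.

\begin{question}[the image of the Nash map]
Can one compute which divisors give the Nash components of a given variety?
\end{question}

\begin{answer}
Yes in characteristic zero, and in any characteristic if a resolution is supplied (Corollary~\ref{cor:nash}).
\end{answer}

\begin{question}[families and reduction modulo $p$]
In a family of varieties, does the number of Nash components take its generic value on a Zariski open set, and not only outside a countable union of subvarieties?
\end{question}

\begin{answer}
Yes, if the generic fiber has characteristic zero (Theorem~\ref{thm:families}).
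\end{answer}

\noindent
Our finite model records a monic polynomial $q$, whose roots are the points where a Jacobian minor vanishes along the arc, together with the arc modulo a power of $tq$. This device comes from Drinfeld's proof~\cite{Drinfeld} of the Grinberg--Kazhdan theorem~\cite{GK} on formal neighborhoods of arcs; see also~\cite{HW}. A formal neighborhood alone does not settle a question about Zariski closures, since the local rings of $X_\infty$ are in general not Noetherian~\cite{CdFD}, and completing them may lose generizations. We get around this by completing only along a finitely generated ideal. Nakayama's lemma, which plays a similar role in~\cite{Reguera}, then provides a generization along which the Jacobian minor has smaller order. The key step is Lemma~\ref{lem:glue}. It uses the Chinese remainder theorem to pass from the model of smaller order to the model of larger order, and so allows an induction.

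We do not treat arcs that lie entirely in the singular locus, and we do not decide whether a given divisor is essential.

\section{Preliminaries}

The ground field $k$ is algebraically closed of arbitrary characteristic. A variety is an integral separated scheme of finite type over $k$. The letters $K$ and $L$ denote field extensions of $k$. We say that a $K$-point of a $k$-scheme lies in a subset if its image does. In statements about algorithms, $k$ is computable, for example $\overline{\mathbb{Q}}$ or $\overline{\mathbb{F}}_p$.

\subsection{Arcs and cylinders}

\begin{definition}[Arcs and wedges]
Let $X\subseteq\AA^N$ be an affine variety. Its \emph{arc space} is the affine scheme $X_\infty$ with $X_\infty(R)=X(R[[t]])$ for every $k$-algebra $R$. For a general variety, $X_\infty$ is obtained by gluing.
\begin{itemize}
 \item A \emph{$K$-arc} is a point $\gamma\in X(K[[t]])$, and its \emph{center} is $\gamma(0)$. It is \emph{degenerate} if it factors through $\Sing X$.
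 \item A \emph{$K$-wedge} is a point $x\in X(K[[s,t]])$, that is, a morphism $\Spec K[[s]]\to X_\infty$. Its \emph{special arc} is $x|_{s=0}$, and its \emph{generic arc} is $x$ regarded as a $K((s))$-arc.
\end{itemize}
\end{definition}

We write $\ord$ for the order in $t$. For a tuple $x$ of power series, $x\bmod t^n$ is its truncation to a tuple of polynomials of degree less than $n$. Such tuples of length $N$ are the points of $\AA^{Nn}$.

\begin{definition}[Cylinders]
Let $X\subseteq\AA^N$ be an affine variety and $A\subseteq\AA^{Nn}$ a constructible set. The set
\[
 \Cyl(A)=\{\gamma\in X_\infty\mid (\gamma\bmod t^n)\in A\}
\]
is called a \emph{cylinder of level $n$}. The cylinders are exactly the constructible subsets of $X_\infty$.
\end{definition}

\begin{example}
For a polynomial $g$ and an integer $b\geqslant 0$, each of the conditions $\ord g(\gamma)=b$ and $\ord g(\gamma)\geqslant b$ defines a cylinder of level $b+1$.
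\end{example}

\begin{definition}[Jacobian data]
Let $X\subseteq\AA^N$ be an affine variety of codimension $c$ with ideal $I$. A \emph{Jacobian datum} $(f,D)$ consists of a tuple $f=(f_1,\ldots,f_c)$ of elements of $I$ and a polynomial $D=h\Delta\notin I$, where $\Delta$ is a $c\times c$ minor of the Jacobian matrix of $f$ and $hI\subseteq\langle f_1,\ldots,f_c\rangle$.
\end{definition}

Near a smooth point of $X$, the ideal $I$ is generated by $c$ elements with independent differentials. Hence there is a Jacobian datum with $D$ nonzero at that point. In particular, every nondegenerate arc $\gamma$ satisfies $D(\gamma)\neq0$ for some Jacobian datum. The factor $h$ ensures that, for every $k$-algebra $R$ that is a domain and every $x\in R^N$,
\begin{equation}\label{eq:onX}
 f(x)=0\ \text{ and }\ D(x)\neq 0\quad\Longrightarrow\quad x\in X(R).
\end{equation}

\subsection{Divisorial valuations and Nash components}

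A \emph{divisorial valuation} on a variety $X$ has the form $v=a\cdot\ord_E$, where $a$ is a positive integer and $E$ is a prime divisor on a normal variety $Y$ with a birational morphism $\pi\colon Y\to X$. After shrinking $Y$, we may assume that $Y$ and $E$ are smooth. The set $\Cont^a(E)\subseteq Y_\infty$ of arcs with order of contact exactly $a$ along $E$ is then irreducible.

\begin{definition}[Maximal divisorial sets \cite{ELM,Ishii08}]
Let $\alpha_v\in X_\infty$ be the image of the generic point of $\Cont^a(E)$. The \emph{maximal divisorial set} $C_X(v)$ is the closure of $\alpha_v$.
\end{definition}

The point $\alpha_v$ depends only on $v$, and $\ord g(\alpha_v)=v(g)$ for every nonzero rational function $g$. Thus different valuations have different maximal divisorial sets.

\begin{definition}[Nash components]
A \emph{Nash component} of $X$ is an irreducible component of the set of arcs centered in $\Sing X$ that contains a nondegenerate arc.
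\end{definition}

In characteristic zero, every irreducible component of this set contains a nondegenerate arc~\cite{IK}. By a \emph{resolution} of $X$ we mean a proper morphism from a smooth variety that is an isomorphism over $X\smallsetminus\Sing X$ and under which the preimage of $\Sing X$ is a divisor.

\section{Main results}

\subsection{A finite model for closures}\label{subsec:model}

Let $X\subseteq\AA^N$ be an affine variety with a Jacobian datum $(f,D)$, and let $A\subseteq\AA^{Nn}$ be constructible. Fix an integer $m\geqslant\max(n,2)$. For $e\geqslant 0$, put $M_e=m(e+1)$. Let $P_e\cong\AA^{e+NM_e}$ be the space of pairs $(q,p)$, where $q$ is a monic polynomial in $t$ of degree $e$ and $p$ is an $N$-tuple of polynomials in $t$ of degree less than $M_e$. We define $W_e\subseteq P_e$ by the congruences
\begin{equation}\label{eq:model}
 f(p)\equiv 0 \pmod{(tq)^m},\qquad D(p)\equiv 0\pmod{q}
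\end{equation}
together with the condition $(p\bmod t^n)\in A$. The congruences say that certain remainders under division by monic polynomials vanish. So they are polynomial equations on $P_e$, and $W_e$ is constructible. To an arc $\gamma$ with $\ord D(\gamma)=e$ we attach the point
\[
 z(\gamma)=(t^e,\ \gamma\bmod t^{M_e})\in P_e .
\]

\begin{theorem}[Finite model]\label{thm:main}
Let $K$ be algebraically closed, and let $\gamma$ be a $K$-arc on $X$ with $\ord D(\gamma)=e<\infty$. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
 \item\label{it:closure} $\gamma$ lies in the closure of $\Cyl(A)$ in $X_\infty$;
 \item\label{it:model} $z(\gamma)$ lies in the closure of $W_e$ in $P_e$;
 \item\label{it:wedge} $\gamma$ is the special arc of a $K$-wedge whose generic arc lies in $\Cyl(A)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $B$ and $C$ be cylinders in the arc space of an affine variety. If $B$ contains no degenerate arc, then $B\cap\overline{C}$ is a cylinder.
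\end{corollary}

\begin{proof}
The cylinders $\{\ord D=e\}$, for all Jacobian data and all $e$, cover $B$. The constructible topology of an affine scheme is quasi-compact, so finitely many of them cover $B$. On each of these, $\overline{C}$ is defined by condition~\ref{it:model}, which involves only $\gamma\bmod t^{M_e}$.
\end{proof}

\subsection{Decidability and uniformity results}

As input to an algorithm, a variety is given by affine charts and their equations, and a divisorial valuation is given by $\pi\colon Y\to X$, $E$, and $a$.

\begin{theorem}[Generalized Nash problem]\label{thm:decide}
There is an algorithm that takes a variety $X$ over $k$ and two divisorial valuations $v,w$ on $X$, and decides whether $C_X(v)\subseteq C_X(w)$.
\end{theorem}

\begin{corollary}[Nash components]\label{cor:nash}
There is an algorithm that takes a variety $X$ over $k$ with a resolution, and lists the valuations $v$ for which $C_X(v)$ is a Nash component. In characteristic zero, the resolution need not be part of the input.
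\end{corollary}

\begin{theorem}[Families]\label{thm:families}
Let $S$ be an integral Noetherian scheme whose function field has characteristic zero. Let $\mathcal{X}\to S$ be a separated morphism of finite type with geometrically integral generic fiber. Then, over a dense open subset of $S$, all geometric fibers are varieties with the same number of Nash components.
\end{theorem}

\begin{remark}
By Noetherian induction, the number of Nash components is a constructible function on the base of any family of varieties over a field of characteristic zero. Taking $S$ to be the spectrum of a ring of algebraic integers shows that this number is preserved by reduction modulo all but finitely many primes.
\end{remark}

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

We keep the notation of Section~\ref{subsec:model} and write $C=\Cyl(A)$. The following example shows what the polynomial $q$ records.

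\begin{example}
Let $X$ be the complex threefold defined by $f=x_1x_2-x_3^2+x_4^5$, which is a counterexample to Nash's original question~\cite{JK}. Take $D=\partial f/\partial x_2=x_1$, and let $C$ consist of the arcs whose four coordinates have order one, so that we may take $n=m=2$. The arc $\gamma=(t^2,\,t^2-t^3,\,t^2,\,t)$ has $e=2$. Put $q=t(t-s^2)$ and
\[
 p=\bigl(t(t-s^2),\ \ t(t-s^2+2s^3-s^4-s^2t-t^2),\ \ t(t-s^2+s^3),\ \ t\bigr).
\]
Then $f(p)=0$ and $D(p)=q$. The pair $(q,p)$ lies in $W_2$ for $s\neq0,1$ and equals $z(\gamma)$ for $s=0$. Hence $\gamma\in\overline{C}$. One of the two zeros of $D(\gamma)$ has moved to $t=s^2$. At that point the equation forces $x_3^2=x_4^5$, which explains the term $s^3$ in the third coordinate. The congruences~\eqref{eq:model} impose such conditions at every root of $q$.
\end{example}

We begin with three standard facts, in the form in which they will be used.

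\begin{lemma}\label{lem:special}
\begin{enumerate}[label=\textup{(\alph*)}]
 \item Every point of $\overline{C}$ is a specialization of a point of $C$.
 \item Let $T$ be a constructible subset of a finite-dimensional affine space $P$ over $k$, and let $K$ be algebraically closed. A point $z\in P(K)$ lies in $\overline{T}$ if and only if some point of $P(K[[s]])$ reduces to $z$ at $s=0$ and lies in $T$ as a $K((s))$-point.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\alpha\in\overline{C}$. As $U$ runs over the principal open neighborhoods of $\alpha$, the constructible sets $C\cap U$ have the finite intersection property. By quasi-compactness of the constructible topology they have a common point, and this point specializes to $\alpha$.

(b) The condition is clearly sufficient. Suppose that $z\in\overline{T}$. The projection $P_K\to P$ is open, so $z$ lies in the closure of an irreducible locally closed set $T'\subseteq T_K$. If $z\in T'$, take the constant point. Otherwise, join $z$ to a point of $T'$ by an irreducible curve in $\overline{T'}$, normalize this curve, and complete it at a point above $z$.
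\end{proof}

The next lemma is Tougeron's form of Hensel's lemma.

\begin{lemma}\label{lem:hensel}
Let $R$ be $K[[t]]$ or $K[[s,t]]$, let $b$ belong to the maximal ideal of $R$, and let $p\in R^N$ satisfy $f(p)\equiv0\pmod{D(p)^2b}$. Then there is $x\in R^N$ with $f(x)=0$ and $x\equiv p\pmod{D(p)b}$.
\end{lemma}

\begin{proof}
Number the variables so that $\Delta$ uses the first $c$ of them. Let $H$ be the corresponding block of the Jacobian matrix at $p$, let $H^*$ be its adjugate, and put $\delta=\det H$ and $b'=h(p)^2b$. Write $f(p)=\delta^2b'w$ with $w\in R^c$. For $y\in R^c$, Taylor's formula and $HH^*=\delta$ give
\[
 f\bigl(p+\delta b'(y,0)\bigr)=\delta^2b'w+\delta b'Hy+\delta^2b'^2Q(y)=\delta b'H\bigl(H^*w+y+b'H^*Q(y)\bigr),
\]
where $Q$ is a tuple of polynomials over $R$. The map $y\mapsto -H^*w-b'H^*Q(y)$ is a contraction of $R^c$, so it has a fixed point. The resulting $x$ is as required, since $D(p)b$ divides $\delta b'$.
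\end{proof}

We also need Weierstrass division over a ring that may fail to be Noetherian.

\begin{lemma}\label{lem:weierstrass}
Let $R$ be a ring that is complete and separated with respect to an ideal $J$. Let $g=\sum_j g_jt^j\in R[[t]]$, where $g_0,\ldots,g_{e-1}\in J$ and $g_e$ is a unit.
\begin{enumerate}[label=\textup{(\alph*)}]
 \item Every element of $R[[t]]$ is uniquely of the form $ga+r$, with $a\in R[[t]]$ and $r\in R[t]$ of degree less than $e$.
 \item We have $g=qu$, where $u\in R[[t]]$ is a unit and $q\in R[t]$ is monic of degree $e$ with $q\equiv t^e\pmod J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=g_-+t^eu_0$, where $g_-$ has degree less than $e$ and $u_0$ is a unit. Let $\tau$ be the operator that discards the terms of degree less than $e$ and divides by $t^e$. A series $F$ has the form $ga+r$ with $\deg r<e$ if and only if $a'=u_0a$ satisfies
\[
 \tau(F)=a'+\tau(g_-u_0^{-1}a').
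\]
If all coefficients of $a'$ lie in $J^i$, then those of $\tau(g_-u_0^{-1}a')$ lie in $J^{i+1}$. By completeness, the equation has a unique solution. This proves (a).

For (b), write $t^e=ga+r$. Reducing modulo $J$ gives $r\equiv0$ and $u_0a\equiv1$. As $J$ lies in the Jacobson radical of $R$, the series $a$ is a unit. Take $q=t^e-r$ and $u=a^{-1}$.
\end{proof}

The following lemma relates the models for different values of $e$. It shows that a deformation at $t=0$ can be made without changing anything at the other roots of $q$.

\begin{lemma}\label{lem:glue}
Let $L$ be algebraically closed, and let $(q,p)\in P_e(L)$ satisfy~\eqref{eq:model}. Write $q=t^{d}q'$ with $q'(0)\neq0$. If the point $(t^{d},\,p\bmod t^{M_{d}})$ lies in $\overline{W_{d}}$, then $(q,p)$ lies in $\overline{W_e}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:special}(b), there is $(q_1,p_1)\in P_{d}(L[[s]])$ that reduces to $(t^{d},\,p\bmod t^{M_{d}})$ and lies generically in $W_{d}$. The congruences~\eqref{eq:model} hold for $(q_1,p_1)$ in $L[[s]][t]$, because the remainders vanish over $L((s))$.

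The monic polynomials $tq_1$ and $q'$ are coprime modulo $s$. Their resultant is therefore a unit of $L[[s]]$, and they generate the unit ideal of $L[[s]][t]$. Put $\tilde q=q_1q'$, so that $(t\tilde q)^m$ is monic of degree $M_e$. By the Chinese remainder theorem, there is a unique tuple $\tilde p\in L[[s]][t]^N$ of degree less than $M_e$ with
\[
 \tilde p\equiv p_1\pmod{(tq_1)^m},\qquad \tilde p\equiv p\pmod{q'^{\,m}}.
\]
Then $f(\tilde p)$ is divisible by both $(tq_1)^m$ and $q'^{\,m}$, and $D(\tilde p)$ is divisible by both $q_1$ and $q'$. So $(\tilde q,\tilde p)$ satisfies~\eqref{eq:model}. Since $m\geqslant n$, we also have $\tilde p\equiv p_1\pmod{t^n}$. Hence $(\tilde q,\tilde p)$ lies generically in $W_e$.

At $s=0$ we have $\tilde q=q$. The tuples $\tilde p|_{s=0}$ and $p$ have degree less than $M_e$ and agree modulo $t^{M_{d}}$ and modulo $q'^{\,m}$, so they are equal. Thus $(q,p)\in\overline{W_e}$.
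\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication \ref{it:wedge}$\implies$\ref{it:closure} holds because the special arc of a wedge is a specialization of its generic arc.

\paragraph{\ref{it:model}$\implies$\ref{it:wedge}.}
By Lemma~\ref{lem:special}(b), there is $(q,p)\in P_e(K[[s]])$ that reduces to $z(\gamma)$ and lies generically in $W_e$. As above, it satisfies~\eqref{eq:model} in $K[[s]][t]$. Write $\gamma=p|_{s=0}+t^{M_e}r$ with $r\in K[[t]]^N$, and set
\[
 p'=p+(tq)^mr\in K[[s,t]]^N .
\]
Then $p'|_{s=0}=\gamma$, and there are series $w$ and $u$ with $f(p')=(tq)^mw$ and $D(p')=qu$. Setting $s=0$ gives
\[
 0=f(\gamma)=t^{M_e}\,w|_{s=0},\qquad D(\gamma)=t^e\,u|_{s=0}.
\]
Thus $s$ divides $w$, and $u$ is a unit. Since $m\geqslant 2$, Lemma~\ref{lem:hensel} applies to $p'$ with $b=st^mq^{m-2}$. It gives $x\in K[[s,t]]^N$ with $f(x)=0$ and $x\equiv p'\pmod{st^m}$.

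We have $x|_{s=0}=\gamma$. In particular $D(x)\neq0$, so $x$ is a wedge on $X$ by~\eqref{eq:onX}. Finally, $x\equiv p'\equiv p\pmod{t^n}$, so the generic arc of $x$ lies in $C$.

\paragraph{\ref{it:closure}$\implies$\ref{it:model}.}
We use induction on $e$, for arcs over all fields at once. Both conditions depend only on the point $\alpha\in X_\infty$ underlying $\gamma$. Give $\overline{C}$ its reduced structure, and let $\cO$ be its local ring at $\alpha$. The morphism $\Spec\cO\to X_\infty$ corresponds to a point $x\in X(\cO[[t]])$. Write
\[
 D(x)=\sum_{j\geqslant0}\delta_jt^j,\qquad J=\langle\delta_0,\ldots,\delta_{e-1}\rangle\subseteq\cO .
\]
The ideal $J$ is contained in the maximal ideal, and $\delta_e$ is a unit.

Suppose first that $J=0$, as is the case when $e=0$. The pair $(t^e,\,x\bmod t^{M_e})$ satisfies~\eqref{eq:model} over $\cO$. It defines a morphism $\Spec\cO\to P_e$ that sends the closed point to $z(\alpha)$. By Lemma~\ref{lem:special}(a), some point of $\Spec\cO$ lies in $C$. The morphism sends this point into $W_e$, so $z(\alpha)\in\overline{W_e}$.

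Now suppose that $J\neq0$, and let $R$ be the $J$-adic completion of $\cO$. As $J$ is finitely generated, $R$ is complete and separated with respect to $JR$, and $R/J^iR=\cO/J^i$ for all $i$ \cite[Tag 05GG]{Stacks}. In particular, $R$ is local with the same residue field as $\cO$.

The ideal $JR$ is not nilpotent. Indeed, $J^iR=0$ would imply $J^i=J^{i+1}$ in $\cO$. Nakayama's lemma would then give $J^i=0$, which is impossible because $\cO$ is reduced and $J\neq0$. Since $JR$ is finitely generated, it follows that some prime $\mathfrak{r}$ of $R$ does not contain $JR$.

By Lemma~\ref{lem:weierstrass}(b), we have $D(x)=qu$ in $R[[t]]$, where $u$ is a unit and $q$ is monic of degree $e$ with $q\equiv t^e\pmod{JR}$. Applying Lemma~\ref{lem:weierstrass}(a) to $(tq)^m$, we write
\begin{equation}\label{eq:division}
 x=p+(tq)^mr,\qquad p\in R[t]^N,\quad \deg p<M_e,\quad r\in R[[t]]^N .
\end{equation}
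Then $(tq)^m$ divides $f(p)$, and $q$ divides $D(p)$, in $R[[t]]$. By the uniqueness in Lemma~\ref{lem:weierstrass}(a), the remainders under polynomial division vanish. So $(q,p)$ satisfies~\eqref{eq:model} in $R[t]$. Reducing~\eqref{eq:division} modulo $JR$ shows that the morphism $\Spec R\to P_e$ given by $(q,p)$ sends the closed point to $z(\alpha)$. It therefore suffices to prove that it sends $\mathfrak{r}$ into $\overline{W_e}$.

Let $L$ be an algebraic closure of the residue field at $\mathfrak{r}$, and denote images over $L$ by a subscript. The arc $x_L$ lies in $\overline{C}$, since $\Spec R\to X_\infty$ factors through $\Spec\cO$. By the choice of $\mathfrak{r}$, the order $d=\ord D(x_L)$ is less than $e$. The induction hypothesis gives
\[
 (t^{d},\ x_L\bmod t^{M_{d}})\in\overline{W_{d}} .
\]
Since $u_L$ is a unit, $q_L=t^{d}q'$ with $q'(0)\neq0$. By~\eqref{eq:division}, $p_L\equiv x_L\pmod{t^{M_{d}}}$. Lemma~\ref{lem:glue} now shows that $(q_L,p_L)\in\overline{W_e}$, which completes the induction.
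\end{proof}

\subsection{Proofs of Theorem~\ref{thm:decide} and Corollary~\ref{cor:nash}}

In the next two lemmas, $X\subseteq\AA^N$ is an affine variety with a Jacobian datum $(f,D)$. The first lemma replaces a maximal divisorial set by an explicit dense cylinder.

\begin{lemma}\label{lem:cylinder}
Given a divisorial valuation $v$ on $X$, one can compute $n>v(D)$ and a constructible set $A_v\subseteq\AA^{Nn}$ such that $\Cyl(A_v)$ is a dense subset of $C_X(v)$ and $\ord D(p)=v(D)$ for all $p\in A_v$.
\end{lemma}

\begin{proof}
Let $v=a\cdot\ord_E$. Shrink $Y$ so that it is smooth and affine and $E$ is smooth with ideal $\langle y\rangle$. Since $Y\to X$ is birational, we can write
\[
 k[Y]=k[X][g_1/g_0,\ldots,g_r/g_0],\qquad y=G/g_0^{\,l},
\]
where $g_0,\ldots,g_r,G$ are polynomials and $g_0$ is nonzero on $X$. These data can be found by elimination. The value of $v$ on a polynomial is found by testing divisibility by powers of $y$ in $k[Y]$. Choose $n$ larger than $v(g_0)$, $v(G)$, and $v(D)$, and define $A_v$ by the conditions
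\[
 \ord g_0=v(g_0),\qquad \ord g_i\geqslant v(g_0)\ \ (1\leqslant i\leqslant r),\qquad \ord G=v(G),\qquad \ord D=v(D).
\]

The arc $\alpha_v$ satisfies these conditions. Conversely, let $\gamma\colon k[X]\to K[[t]]$ satisfy them. It extends to a homomorphism $k[X][1/g_0]\to K((t))$. The extension maps $k[Y]$ into $K[[t]]$ and sends $y$ to a series of order $v(G)-l\,v(g_0)=a$. Thus $\gamma$ is the image of an arc in $\Cont^a(E)$, and so $\alpha_v\in\Cyl(A_v)\subseteq C_X(v)$.
\end{proof}

\begin{lemma}\label{lem:test}
Let $A,B\subseteq\AA^{Nn}$ be constructible, and let $e<n$ be such that $\ord D(p)=e$ for all $p\in B$. Form $W_e$ from $A$ as in Section~\ref{subsec:model}. Let $T$ be the constructible set of $N$-tuples $p$ of polynomials of degree less than $M_e+e$ such that
\[
 f(p)\equiv0\pmod{t^{M_e+e}},\qquad (p\bmod t^n)\in B,
\]
and put $\rho(p)=(t^e,\,p\bmod t^{M_e})$. Then
\begin{equation}\label{eq:test}
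 \Cyl(B)\subseteq\overline{\Cyl(A)}\quad\iff\quad\rho(T)\subseteq\overline{W_e}.
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:main}, it is enough to show that, for every $K$, the set $\rho(T(K))$ consists exactly of the points $z(\gamma)$ for $K$-arcs $\gamma$ in $\Cyl(B)$.

If $\gamma\in\Cyl(B)$, then $\gamma\bmod t^{M_e+e}$ lies in $T$ and is sent to $z(\gamma)$ by $\rho$. Conversely, let $p\in T(K)$. Then $\ord D(p)=e<M_e$, so Lemma~\ref{lem:hensel} applies with $b=t^{M_e-e}$. It gives $\gamma\equiv p\pmod{t^{M_e}}$ with $f(\gamma)=0$. As $\ord D(\gamma)=e$, this is an arc on $X$ by~\eqref{eq:onX}. It lies in $\Cyl(B)$ because $M_e\geqslant n$, and $z(\gamma)=\rho(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decide}]
Choose an affine open set $U\subseteq X$ that meets the center of $v$. If $U$ does not meet the center of $w$, then no arc of $C_X(w)$ is centered in $U$, and the inclusion fails. Otherwise, $U_\infty$ is an open subset of $X_\infty$ containing $\alpha_v$ and $\alpha_w$. So we may replace $X$ by $U$ and assume that $X\subseteq\AA^N$ is affine with ideal $I$.

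Among generators of $I$, choose $f_1,\ldots,f_c$ with a Jacobian minor $\Delta\notin I$. They generate $I$ at the generic point of $X$, so the ideal quotient $\langle f\rangle:I$ contains some $h\notin I$. This gives a Jacobian datum.

Compute $A_v$ and $A_w$ by Lemma~\ref{lem:cylinder}, with a common value of $n$. Then $C_X(v)\subseteq C_X(w)$ if and only if $\Cyl(A_v)\subseteq\overline{\Cyl(A_w)}$. By Lemma~\ref{lem:test} with $e=v(D)$, this is equivalent to $\rho(T)\subseteq\overline{W_e}$. The sets $T$ and $W_e$ are given by explicit equations and inequations in finitely many variables. Gr\"obner bases compute equations for $\overline{W_e}$ and decide whether their pullbacks vanish on $T$ \cite[Chapters 3 and 4]{CLO}.
\end{proof}

\begin{remark}
The right-hand side of~\eqref{eq:test} can be checked on the $k$-points of $T$. Together with Theorem~\ref{thm:main}, this shows that $C_X(v)\subseteq C_X(w)$ if and only if every $k$-arc in $\Cyl(A_v)$ is the special arc of a $k$-wedge with generic arc in $\Cyl(A_w)$. No assumption on the cardinality of $k$ is needed.
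\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:nash}]
Let $\pi\colon Y\to X$ be a resolution, and let $E_1,\ldots,E_r$ be the irreducible components of $\pi^{-1}(\Sing X)$. We recall Nash's argument~\cite{Nash}. By the valuative criterion of properness, a nondegenerate arc centered in $\Sing X$ lifts to an arc on $Y$ centered in some $E_i$. Since $Y$ is smooth, the arcs centered in $E_i$ form an irreducible set, and the closure of its image is $C_X(\ord_{E_i})$. The generic point of this closure is a nondegenerate arc centered in $\Sing X$. Nondegenerate arcs form an open subset of $X_\infty$. Hence the Nash components are the maximal elements among
\[
 C_X(\ord_{E_1}),\ \ldots,\ C_X(\ord_{E_r}).
\]
Theorem~\ref{thm:decide} determines all inclusions between these sets. In characteristic zero, a resolution can be computed~\cite{BM,BGMW}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:families}}

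We may assume that $S$ is affine. Let $\Omega$ be an algebraic closure of its function field. Choose a resolution of $\mathcal{X}_\Omega$, and let $E_1,\ldots,E_r$ be the components of the preimage of the singular locus. For each ordered pair $(E_i,E_j)$, make the choices from the proof of Theorem~\ref{thm:decide}. These consist of an affine chart and, if it meets both centers, a Jacobian datum and the data of Lemma~\ref{lem:cylinder} for both divisors.

All of these objects are defined over a finitely generated $\cO(S)$-subalgebra of $\Omega$. Let $S'$ be its spectrum. By the standard results on spreading out \cite[\S\S 8--9]{EGA}, we may shrink $S'$ so that the following hold at every geometric point $s$ of $S'$:
\begin{itemize}
 \item $\mathcal{X}_s$ is a variety, the resolution specializes to a resolution of $\mathcal{X}_s$, and the $E_{i,s}$ are the distinct irreducible components of the preimage of $\Sing\mathcal{X}_s$;
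 \item each chosen chart meets the same centers as it does over $\Omega$, and each Jacobian datum specializes to a Jacobian datum;
 \item the data of Lemma~\ref{lem:cylinder} specialize to data of the same kind for $E_{i,s}$, with the same orders of $g_0$, $G$, and $D$.
\end{itemize}
For the last item, write each of the three functions as a power of $y$ times a function that does not vanish identically on the divisor. This property persists on a dense open subset of $S'$.

It follows that, for each pair, the sets $\rho(T)$ and $W_e$ of Lemma~\ref{lem:test} are the fibers of constructible subsets of one affine space over $S'$. The inclusion $\rho(T)_s\subseteq\overline{(W_e)_s}$ says that $(W_e)_s$ is dense in $(W_e)_s\cup\rho(T)_s$. This is a constructible condition on $s$ \cite[Proposition 9.5.3]{EGA}. After shrinking $S'$ again, each of these finitely many conditions holds either everywhere or nowhere.

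The inclusions between the sets $C_{\mathcal{X}_s}(\ord_{E_{i,s}})$ are then independent of $s$. By the proof of Corollary~\ref{cor:nash}, so is the number of Nash components. Finally, the image of $S'\to S$ contains a dense open set by Chevalley's theorem, and every geometric point of that set lifts to $S'$. \qed

\end{document}
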